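\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\gexp}{gexp}
\DeclareMathOperator{\tr}{Tr}

\title[Geodesic random walks on Alexandrov spaces]{Geodesic random walks on Alexandrov spaces via hinge comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the functional central limit theorem for geodesic random walks on every Alexandrov space of finite dimension $n\geq 2$ with curvature bounded below. At each step the walk picks a uniformly distributed direction and follows the gradient exponential map, a quasigeodesic, or any other rule that respects hinge comparison. From every starting point, the rescaled walk converges to the Brownian motion of the space. The boundary may be non-empty and the singular set may be dense. These walks need not preserve the volume, or even its null sets. In place of reversibility we use an estimate of Alexandrov--Bakelman--Pucci type for occupation times, which we derive from comparison geometry.
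\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n$, and let a particle on $M$ repeatedly pick a uniform direction and travel a length $\eps$ along the corresponding geodesic. One step acts on a smooth function by
\begin{equation}\label{eq:taylor}
\E\,\phi(\exp_x(\eps\xi))=\phi(x)+\frac{\eps^2}{2n}\Delta\phi(x)+o(\eps^2),
\end{equation}
uniformly in $x$. Hence, if each step lasts a time $\eps^2/2n$, the walk converges to the diffusion generated by $\Delta$. This is J{\o}rgensen's central limit theorem \cite{Jor} (see also \cite{Pin}). It builds Brownian motion out of geodesics and angles.

Both ends of this statement make sense on an Alexandrov space with curvature bounded below. Every point has a space of directions with a natural probability measure, and Perelman and Petrunin gave a canonical way to travel in every direction, the gradient exponential map \cite{PP,Pet07}. Kuwae, Machigashira and Shioya constructed the Laplacian and its diffusion from a Dirichlet form \cite{KMS}. The classical argument, however, does not connect the two:
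\begin{itemize}
\item the injectivity radius may vanish everywhere, and singular points may be dense \cite{OS};
\item there is no class of smooth test functions, and near a singular point the error in \eqref{eq:taylor} can have order $\eps$;
\item the step may send a set of positive volume into a null set, so that it does not even act on $L^2$.
\end{itemize}

Our goal is to show that the central limit theorem holds nevertheless, on all these spaces and from all starting points (Theorem~\ref{t:main}). We ask only that the endpoint of a step obey Toponogov's hinge inequality, as the endpoint of a geodesic does. No boundary condition is built into this requirement, and the reflection appears by itself in the limit.

The problem arises in the work of von Renesse \cite{vR}, who reduced the construction of Brownian couplings to a comparison inequality and a central limit theorem. He carried this out beyond the smooth case for a class of Riemannian polyhedra. Sturm \cite{St98} obtained diffusions on more general metric measure spaces as $\Gamma$-limits of symmetric forms defined by integration over balls. For Alexandrov spaces without boundary, the works of Kapovitch--Lytchak--Petrunin \cite{KLP} and Bru\`e--Mondino--Semola \cite{BMS} give an almost everywhere defined geodesic flow that preserves the Liouville measure. This yields a reversible walk, defined from almost every point. To our knowledge, the central limit theorem on a general Alexandrov space has remained open. Our proof does not use the geodesic flow.

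The proof has two parts. In the first we regularize a function in the domain of $\Delta$ by inf-convolution. The result is semiconcave, and has almost the same upper bound on its Laplacian. This device goes back to Petrunin \cite{Pet03} and Zhang--Zhu \cite{ZZ12}, and we use the heat flow argument of Mondino--Semola \cite{MS}. For the regularized function, \eqref{eq:taylor} holds as an inequality outside a set of small volume. On that set, hinge comparison bounds the error from above by $O(\eps^2)$.

The second and main part shows that the walk spends little time in sets of small volume (Theorems~\ref{t:abp} and~\ref{t:small}). Discrete Alexandrov--Bakelman--Pucci estimates play this role for balanced walks in $\mathbb{Z}^n$ and $\R^n$ \cite{Law,KT,ABP}. The use of distance functions in place of affine ones is due to Cabr\'e \cite{Cab}. The new point is that the hinge inequality for one step, taken at one regular point, replaces the Jacobian estimate on the contact set.

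Section~\ref{s:prelim} lists the known facts that we use. Section~\ref{s:walks} defines the walks and states the limit theorem, and Section~\ref{s:occupation} states the occupation estimates. All proofs are postponed to Section~\ref{s:proofs}, except for a measurability check, which is in Appendix~\ref{a:borel}.

\section{Alexandrov spaces and their Brownian motion}\label{s:prelim}

We refer to \cite{BGP,AKP} for background. Throughout, $X$ is a complete Alexandrov space of finite dimension $n\geq2$ and curvature $\geq-1$, possibly with boundary. Any other lower bound reduces to this one by scaling. Bounded closed subsets of $X$ are compact.

We write $|xy|$ for the distance, $B(x,r)$ for open balls, and $m$ for the $n$-dimensional Hausdorff measure. The space of directions $\Sigma_x$ carries its $(n-1)$-dimensional Hausdorff measure $|\cdot|$, and $|\Sigma_x|\leq|\Sph|$. The point $x$ is \emph{regular} if $\Sigma_x=\Sph\subset\R^n$.

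We denote by $\Uparrow_x^p\subset\Sigma_x$ the set of directions of shortest paths from $x$ to $p$, and by $D_x(t)\subset\Sigma_x$ the compact set of directions of shortest paths of length $t$. For $\xi\in D_x(t)$, the endpoint of the path is $\exp_x(t\xi)$.

\subsection{Comparison geometry}

\begin{itemize}
\item[(A1)] \emph{Hinge comparison} \cite{BGP}. If $\zeta\in\Uparrow_x^p$ and $\xi\in\Uparrow_x^q$, then
\[
\cosh|pq|\leq\cosh|xp|\cosh|xq|-\sinh|xp|\sinh|xq|\cos\angle(\zeta,\xi).
\]
Thus $\exp_x$ is a $1$-Lipschitz map from a subset of the hyperbolic cone over $\Sigma_x$ onto $X$. In particular, for Borel $F\geq0$,
\begin{equation}\label{eq:polar}
\int_XF\,dm\leq\int_0^\infty\int_{D_x(t)}F(\exp_x(t\xi))\,d\xi\,\sinh^{n-1}t\,dt.
\end{equation}

\item[(A2)] \emph{Bishop--Gromov comparison} \cite{BGP,St06}. One has
\[
m(B(x,r))=|\Sph|\int_0^r\theta_x(t)\sinh^{n-1}t\,dt,
\]
where $\theta_x$ is right-continuous and non-increasing, with $\theta_x(0)=|\Sigma_x|/|\Sph|$. Hence metric spheres are null, and $m(B(x,r))$ is comparable to $r^n$ when $x$ and $r$ stay bounded. By the same comparison in $\Sigma_x$, the angle between a fixed direction $\zeta$ and a uniform direction is stochastically smaller than on $\Sph$. Therefore
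\begin{equation}\label{eq:meancos}
\int_{\Sigma_x}\cos\angle(\zeta,\xi)\,d\xi\geq0.
\end{equation}

\item[(A3)] \emph{Regular points.} Almost every point is regular \cite{BGP,OS}. If one end of a shortest path is regular, then so are its interior points. Indeed, the spaces of directions along the interior are isometric \cite{Pet98}, and $|\Sigma_x|$ is lower semicontinuous in $x$.

If $y$ is regular and $\Uparrow_y^p=\{\zeta\}$, the first variation formula reads
\[
|p\exp_y(t\xi)|=|py|-t\langle\zeta,\xi\rangle+o(t),
\]
uniformly in $\xi\in D_y(t)$ \cite{OS}.

\item[(A4)] \emph{Distance coordinates} \cite[\S5 and \S9]{BGP}. Let $y$ be regular. There are points $q_1,\dots,q_n$, joined to $y$ by unique shortest paths with linearly independent directions, such that $\Psi=(|q_1\,\cdot|,\dots,|q_n\,\cdot|)$ is a bi-Lipschitz homeomorphism from a neighborhood of $y$ onto an open subset of $\R^n$.

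Suppose that $X$ is the pointed Gromov--Hausdorff limit of $n$-dimensional spaces $X_j$ of curvature $\geq-1$. Then, on some closed ball centered at $\Psi(y)$, the map $\Psi^{-1}$ is the uniform limit of continuous maps with values in $X_j$. These are the inverses of the coordinates given by approximating strainers.

\item[(A5)] \emph{Second derivatives} (\cite{Per}; see also \cite{ZZ12,AB}). Let $f$ be locally Lipschitz and semiconcave. At almost every regular point $x$ there are $b\in\R^n$ and a quadratic form $Q_x$ such that
\begin{equation}\label{eq:perelman}
f(\exp_x(t\xi))=f(x)+t\langle b,\xi\rangle+\tfrac12t^2Q_x(\xi)+o(t^2),
\end{equation}
uniformly in $\xi\in D_x(t)$. On $X\setminus\partial X$, the distributional Laplacian of $f$ is a signed Radon measure whose absolutely continuous part is $(\tr Q_x)\,m$.
\end{itemize}

\subsection{The heat semigroup}

Let $H_t=e^{t\Delta}$ be the semigroup of the Dirichlet form $\int|\nabla f|^2dm$, whose domain is the closure of the compactly supported Lipschitz functions \cite{KMS}. These functions need not vanish on $\partial X$, so the boundary condition is the Neumann one. We call the associated diffusion \emph{Brownian motion}.

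\begin{itemize}
\item[(A6)] The space $(X,m)$ is $\mathrm{RCD}(-(n-1),n)$ \cite{Pet11,ZZ10,AGS}. Hence $H_t$ is conservative and has a continuous kernel with Gaussian bounds \cite{JLZ}, so it is a Feller semigroup on $C_0(X)$. Its transition probabilities satisfy \cite{GKO,AGS}
\begin{equation}\label{eq:contraction}
W_2\big(H_t(x,\cdot),H_t(p,\cdot)\big)\leq e^{(n-1)t}|xp|,
\end{equation}
where $W_2$ is the quadratic Wasserstein distance.
\end{itemize}

We write $\mathcal D\subset C_0(X)$ for the domain of the Feller generator $\Delta$. Brownian motion started at $x$ is the only solution of the martingale problem for $(\Delta,\mathcal D)$ started at $x$ \cite[Ch.~4, Thm.~4.1]{EK}.

\section{Geodesic random walks in the Alexandrov setting}\label{s:walks}

\subsection{Geodesic steps}

The length of a step may be random. Fix a probability measure $\nu$ on $(0,1]$, normalized so that $1$ is in its support. The Dirac mass at $1$ gives steps of fixed length. For $\eps\in(0,1]$, the duration of a step is
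\[
\delta:=\frac{\eps^2}{2n}\int r^2\,d\nu(r).
\]

\begin{definition}\label{d:step}
A Markov kernel $P_\eps$ on $X$ is a \emph{geodesic step of size $\eps$} if for every $x\in X$ there is a random triple $(\rho,\xi,Y)$ with the following properties:
\begin{itemize}
\item[(i)] $\rho$ has law $\nu$, the direction $\xi$ is uniform on $\Sigma_x$, and the two are independent;
\item[(ii)] $Y$ has law $P_\eps(x,\cdot)$;
\item[(iii)] almost surely, for all $p\in X$ and $\zeta\in\Uparrow_x^p$,
\begin{equation}\label{eq:hinge}
\cosh|pY|\leq\cosh|px|\cosh(\eps\rho)-\sinh|px|\sinh(\eps\rho)\cos\angle(\zeta,\xi).
\end{equation}
For $p=x$ the last term is read as zero.
\end{itemize}
The Markov chain $(Z^\eps_k)_{k\geq0}$ with kernel $P_\eps$ is a \emph{geodesic random walk}.
\end{definition}

\begin{rmk}\label{r:agree}
The choice $p=x$ in \eqref{eq:hinge} gives $|xY|\leq\eps$. If $\xi\in D_x(\eps\rho)$, the choice $p=\exp_x(\eps\rho\,\xi)$ gives $Y=\exp_x(\eps\rho\,\xi)$. So the walk follows a shortest path whenever there is one with the chosen direction and length.
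\end{rmk}

\begin{example}[Gradient exponential]\label{ex:gexp}
The gradient exponential map $\gexp_x$ for the curvature bound $-1$ is a $1$-Lipschitz extension of $\exp_x$ to the whole hyperbolic cone over $\Sigma_x$ \cite{Pet07,AKP}. Hence $Y=\gexp_x(\eps\rho\,\xi)$ satisfies \eqref{eq:hinge}. Its law is a Borel function of $x$ (Appendix~\ref{a:borel}), so every $X$ carries a canonical geodesic random walk.
\end{example}

\begin{example}[Quasigeodesics]
A quasigeodesic $\gamma$ issues from every point in every direction \cite{PP,Pet07}. The function $g(t)=\cosh|p\gamma(t)|$ satisfies $g''\leq g$, and its right derivative at $0$ is at most $-\sinh|px|\cos\angle(\zeta,\xi)$. This gives \eqref{eq:hinge} for $Y=\gamma(\eps\rho)$. Quasigeodesics may branch, and any choice among them that defines a Markov kernel is allowed. On a Riemannian manifold this is the classical walk.
\end{example}

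\begin{example}[Convex sets]\label{ex:convex}
Let $X\subset\R^n$ be closed and convex, with non-empty interior. Let $Y$ be the point of $X$ nearest to $x+\eps\rho\,\xi$. Then $|pY|\leq|p-x-\eps\rho\,\xi|$ for all $p\in X$, which implies \eqref{eq:hinge}. From points near $\partial X$, this step lands on the null set $\partial X$ with positive probability.
\end{example}

\subsection{The central limit theorem}

\begin{theorem}\label{t:main}
Let $X$ be a complete Alexandrov space of finite dimension $n\geq2$ and curvature $\geq-1$, with or without boundary. For each $\eps\in(0,1]$, let $Z^\eps$ be a geodesic random walk with steps of size $\eps$, started at $x_\eps$. If $x_\eps\to x$ as $\eps\to0$, then
\[
\big(Z^\eps_{\lfloor t/\delta\rfloor}\big)_{t\geq0}
\]
converges in law, in the Skorokhod space, to Brownian motion started at $x$.
\end{theorem}

Applied to Example~\ref{ex:gexp}, the theorem expresses the heat semigroup as a limit of iterated averages over the spaces of directions.

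\begin{cor}\label{c:chernoff}
For every bounded continuous $\psi$ and every $t\geq0$, the functions $P_\eps^{\lfloor t/\delta\rfloor}\psi$ converge to $H_t\psi$ uniformly on bounded sets. If $X$ is compact and $\pi_\eps$ is an invariant probability measure of $P_\eps$, then $\pi_\eps\to m/m(X)$ weakly.
\end{cor}

\begin{rmk}
Condition \eqref{eq:hinge} cannot be replaced by its two consequences in Remark~\ref{r:agree}. On the half-plane $\{x^2\geq0\}$, move from $x$ to $x+\eps\xi$ if this point lies in the half-plane, and to $x+(\eps,0)$ otherwise. Start at an interior point. If $q$ is the probability of the second case, then the mean horizontal increment is $\eps q$ and the mean vertical increment is at most $\eps q$. Thus $x^1-x^2$ is a submartingale along the walk. Along reflected Brownian motion it is not a local submartingale, so the conclusion of Theorem~\ref{t:main} fails.
\end{rmk}

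\begin{rmk}
Our proof gives no rate of convergence, because the expansion \eqref{eq:perelman} is not quantitative.
\end{rmk}

\section{Occupation estimates}\label{s:occupation}

Fix a ball $\Omega=B(o,R)$ and a time $T>0$. Let $\tau$ be the first index $k\geq0$ with $Z^\eps_k\notin\Omega$. For a Borel set $A\subset\Omega$, the largest mean time spent in $A$ is
\[
\mathcal O_\eps(A):=\sup_{x\in X}\ \delta\,\E_x\,\#\{k\leq T/\delta \mid k<\tau,\ Z^\eps_k\in A\}.
\]
We write $A^\eps$ for the open $\eps$-neighborhood of $A$.

\begin{theorem}\label{t:abp}
There are $C,\eps_0>0$, depending only on $X$, $\nu$, $\Omega$ and $T$, such that
\[
\mathcal O_\eps(A)\leq C\,m(A^\eps)^{1/n}
\]
for every geodesic step of size $\eps<\eps_0$ and every Borel set $A\subset\Omega$.
\end{theorem}

Example~\ref{ex:convex} shows that $m(A^\eps)$ cannot be replaced by $m(A)$. The following asymptotic statement does hold without thickening.

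\begin{theorem}\label{t:small}
Let $P_\eps$ be a family of geodesic steps, and let $A_\eps\subset\Omega$ be Borel sets with $m(A_\eps)\to0$. Then $\mathcal O_\eps(A_\eps)\to0$ as $\eps\to0$.
\end{theorem}

\section{Proofs}\label{s:proofs}

We write $P=P_\eps$ and $Z=Z^\eps$. The letter $C$ denotes constants that do not depend on $\eps$ or on the choice of step. Note that $\delta\leq1/4$, and that $\delta$ is a fixed multiple of $\eps^2$.

\subsection{Displacement of the walk}

For $p\in X$, set $c_p(x):=\cosh|px|$.

\begin{lemma}\label{l:drift}
One has $Pc_p\leq(1+2n\delta)c_p$. For all $x\in X$ and $t,r>0$,
\begin{equation}\label{eq:max}
\Prob_x\Big(\max_{k\leq t/\delta}|xZ_k|\geq r\Big)\leq\frac{e^{2nt}-1}{\cosh r-1}.
\end{equation}
\end{lemma}

\begin{proof}
Take expectations in \eqref{eq:hinge}, and use \eqref{eq:meancos} and the inequality $\cosh s\leq1+s^2$ for $s\leq1$. This gives the first claim. Hence $(1+2n\delta)^{-k}c_x(Z_k)$ is a supermartingale under $\Prob_x$. Let $\sigma$ be the minimum of $\lfloor t/\delta\rfloor$ and the first index with $|xZ_k|\geq r$. Optional stopping gives $\E_xc_x(Z_\sigma)\leq e^{2nt}$, and \eqref{eq:max} is Markov's inequality for $c_x(Z_\sigma)-1$.
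\end{proof}

\subsection{Comparison with averages over shells}

For $t>0$ and $0<h\leq\eps$, put
\[
\mathcal S(x,t,h):=\{y\mid t<|xy|\leq t+h\},\qquad v(t,h):=|\Sph|\int_t^{t+h}\sinh^{n-1}s\,ds,
\]
and define
\[
S_h\psi(x):=\int\frac{1}{v(\eps r,h)}\int_{\mathcal S(x,\eps r,h)}\psi\,dm\,d\nu(r).
\]
The operator $S_h$ is symmetric with respect to $m$. It maps $C_c(X)$ into itself, because spheres are null. By (A2),
\begin{equation}\label{eq:mass}
\theta_x(2\eps)\leq S_h1(x)\leq1.
\end{equation}

\begin{lemma}\label{l:shell}
Let $\psi\in C_c(X)$ be non-negative, with modulus of continuity $\omega_\psi$. Then
\[
S_h\psi\leq P\psi+\omega_\psi(h).
\]
\end{lemma}

\begin{proof}
Let $\eps r<t\leq\eps r+h$ and $\xi\in D_x(t)$. Then $\xi\in D_x(\eps r)$, and $\exp_x(t\xi)$ is within distance $h$ of $\exp_x(\eps r\xi)$. So \eqref{eq:polar} gives
\[
\frac{1}{v(\eps r,h)}\int_{\mathcal S(x,\eps r,h)}\psi\,dm\leq\frac{1}{|\Sph|}\int_{D_x(\eps r)}\psi(\exp_x(\eps r\xi))\,d\xi+\omega_\psi(h).
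\]
Integrate in $r$, and use $|\Sigma_x|\leq|\Sph|$ and Remark~\ref{r:agree}.
\end{proof}

A first consequence is that the volume is almost invariant.

\begin{lemma}\label{l:invariant}
For every ball $B=B(o,L)$ there are numbers $\beta_\eps\to0$ such that, for all Borel functions $g:X\to[0,1]$,
\[
\int_BPg\,dm\leq\int_Xg\,dm+\beta_\eps.
\]
\end{lemma}

\begin{proof}
Let $\mu(g):=\int_BPg\,dm$, which defines a measure of total mass $m(B)$. Let $B':=B(o,L-2\eps)$, and let $\psi\in C_c(B')$ be non-negative. Then $S_h\psi$ vanishes outside $B$. By Lemma~\ref{l:shell}, the symmetry of $S_h$, and \eqref{eq:mass},
\[
\mu(\psi)+m(B)\,\omega_\psi(h)\geq\int S_h\psi\,dm=\int\psi\,S_h1\,dm\geq\int\psi(y)\,\theta_y(2\eps)\,dm(y).
\]
Letting $h\to0$, we see that $\mu$ dominates the measure $\theta_y(2\eps)\one_{B'}(y)\,dm(y)$, which is at most $m$. The difference between $\mu$ and this measure has mass
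\[
\beta_\eps:=m(B)-\int_{B'}\theta_y(2\eps)\,dm(y).
\]
It tends to $0$ because $\theta_y(2\eps)\to1$ at every regular point $y$.
\end{proof}

A second consequence is that two steps spread the walk over a definite volume, even near singular points. This is where we use $n\geq2$.

\begin{lemma}\label{l:two}
For every ball $B$ there is $c\in(0,1)$ with the following property. For every geodesic step of size $\eps<c$ and every $x_0\in B$, there is $z_0\in X$ such that
\begin{equation}\label{eq:two}
P^2(x,\cdot)\geq c\,\eps^{-n}\,m|_{B(z_0,c\eps)}\qquad\text{for all }x\in B(x_0,c\eps).
\end{equation}
\end{lemma}

Necessarily $B(z_0,c\eps)$ lies within distance $2\eps$ of each such $x$. By (A2), the mass of the right-hand side of \eqref{eq:two} is then at least a constant $c_1>0$.

\begin{proof}
Suppose that the claim fails for $c=1/j$, with size $\eps_j<1/j$ and center $x_j\in B$. Let $X_j$ be the space $X$ with distances divided by $\eps_j$. Along a subsequence, $(X_j,x_j)$ converges to an unbounded Alexandrov space $(X_\infty,p_1)$. It has dimension $n$, since the unit balls of $X_j$ around $x_j$ have volume bounded below.

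Join $p_1$ to a regular point at distance greater than $1$, and let $y$ be the point of this shortest path with $|p_1y|=1$. By (A3), $y$ is regular. The shortest path from $y$ to $p_1$ is unique, because shortest paths do not branch.

The complement of $B(y,2)$ has positive volume. By \eqref{eq:polar}, the set $D_y(2)$ has positive measure in $\Sph$, and so it spans $\R^n$. Taking midpoints of shortest paths of length $2$, we find points $p_2,\dots,p_n$ at distance $1$ from $y$ such that $p_1,\dots,p_n$ are joined to $y$ by unique shortest paths with linearly independent directions.

Let $\Phi:=(|p_1\,\cdot|,\dots,|p_n\,\cdot|)$, and let $\Psi$ be the coordinates of (A4) at $y$. By the first variation formula, $\Phi\circ\Psi^{-1}$ is differentiable at $\Psi(y)$, with invertible differential. Brouwer's theorem then gives a small closed ball $U$ centered at $\Psi(y)$, and a number $s\in(0,1)$, such that
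\begin{equation}\label{eq:brouwer}
F(U)\supset[1-s,1+s]^n\quad\text{for every continuous $F:U\to\R^n$ with }\sup_U|F-\Phi\circ\Psi^{-1}|\leq s.
\end{equation}

Let $\sigma_j:U\to X_j$ be continuous maps converging uniformly to $\Psi^{-1}$. Choose $p_i^j\in X_j$ converging to $p_i$, for $i\geq2$. We now return to the distance of $X$, and write $\eps=\eps_j$ and $z_0=p_2^j$. For $x\in B(x_j,s\eps/4)$ and $z\in B(z_0,s\eps/4)$, consider the $\sqrt n$-Lipschitz map
\[
\Phi_{x,z}:=(|x\,\cdot|,|z\,\cdot|,|p_3^j\,\cdot|,\dots,|p_n^j\,\cdot|):X\to\R^n.
\]
For large $j$, property \eqref{eq:brouwer} applies to $F=\eps^{-1}\Phi_{x,z}\circ\sigma_j$, for all such $x$ and $z$. So the image of $\Phi_{x,z}$ contains the cube $[\eps-s\eps,\eps+s\eps]^n$. It follows that, for $r,r'\in I:=(1-s,1]$ and $h,h'\leq s\eps$,
\[
m\big(\mathcal S(x,\eps r',h')\cap\mathcal S(z,\eps r,h)\big)\geq n^{-n/2}\,hh'\,(2s\eps)^{n-2}.
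\]
We have $\nu(I)>0$ and $v(\eps r,h)\leq Ch\eps^{n-1}$. By Fubini's theorem, there is $c'>0$, independent of $j$, $h$ and $h'$, such that for non-negative $\psi\in C_c(X)$
\[
S_{h'}S_h\psi(x)\geq c'\eps^{-n}\int_{B(z_0,s\eps/4)}\psi\,dm.
\]
Two applications of Lemma~\ref{l:shell} give
\[
P^2\psi\geq S_{h'}S_h\psi-\omega_{S_h\psi}(h')-\omega_\psi(h).
\]
Let $h'\to0$, and then $h\to0$. We obtain \eqref{eq:two} at $x_j$ with the constant $\min(c',s/4)$, and therefore with the constant $1/j$ when $j$ is large. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:abp}}

Let $c$ be given by Lemma~\ref{l:two} for the ball $\Omega$, and let $\eps<c$. Define the Borel function
\[
u(x):=\delta\,\E_x\sum_{k<\tau}(1-\delta)^k\one_A(Z_k),\qquad M:=\sup_Xu.
\]
Then $0\leq u\leq1$, and $u$ vanishes outside $\Omega$. Since $\mathcal O_\eps(A)\leq e^{2T}M$, it is enough to bound $M$, and we may assume $M>0$. The Markov property gives $u\leq\delta\one_A+(1-\delta)Pu$ on all of $X$. Hence
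\begin{equation}\label{eq:sub}
Pu\geq u-\delta\quad\text{on }X,\qquad Pu\geq(1+\delta)u\quad\text{on }X\setminus A.
\end{equation}

\emph{Step 1: contact points.} Put $C_1:=\cosh(2R+3)$, so that $c_p\leq C_1$ on $B(o,R+3)$ for all $p\in\Omega$. Put $\eta:=M/(8nC_1)$. For $p\in\Omega$, define
\[
e_p:=\sup_X(u-\eta c_p)-(u-\eta c_p)\geq0,
\]
and choose a point $x_p$ with $e_p(x_p)\leq\delta M/8$. By Lemma~\ref{l:drift},
\begin{equation}\label{eq:ep}
Pe_p\leq e_p-(Pu-u)+\delta M/4\qquad\text{on }B(o,R+3).
\end{equation}
The supremum in the definition of $e_p$ is at least $M-\eta C_1\geq15M/16$. Hence $u(x_p)\geq M/2$, and in particular $x_p\in\Omega$. If $x_p$ were not in $A$, then \eqref{eq:sub} and \eqref{eq:ep} would give
\[
0\leq Pe_p(x_p)\leq\delta M\left(\tfrac18-\tfrac12+\tfrac14\right)<0.
\]
Therefore $x_p\in A$. The same two inequalities give $Pe_p\leq e_p+2\delta$ on $B(o,R+3)$, so
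\begin{equation}\label{eq:twostep}
P^2e_p(x_p)\leq5\delta.
\end{equation}

\emph{Step 2: close contact points have close centers.} We claim that
\begin{equation}\label{eq:close}
|pp'|\leq C\eps/M\qquad\text{whenever }x_p,x_{p'}\in B(x_0,c\eps)\text{ for some }x_0\in\Omega.
\end{equation}
By \eqref{eq:two} and \eqref{eq:twostep}, the average of $e_p+e_{p'}$ over $B(z_0,c\eps)$ is at most $10\delta/c_1$. Almost every point is regular, so there is a regular point $z\in B(o,R+3)$ with
\[
e_p(z)+e_{p'}(z)\leq10\delta/c_1.
\]
Choose $\zeta\in\Uparrow_z^p$ and $\zeta'\in\Uparrow_z^{p'}$, and consider the vectors
\[
a:=\sinh|pz|\,\zeta,\qquad a':=\sinh|p'z|\,\zeta'
\]
of $\R^n$. We take $a=0$ if $p=z$, and $a'=0$ if $p'=z$. Let $(\rho,\xi,Y)$ be the triple of Definition~\ref{d:step} at $z$, and set
\[
N:=e_p(z)+u(z)-u(Y)+\eta\,c_p(z)\big(\cosh(\eps\rho)-1\big)-\eta\sinh(\eps\rho)\langle a,\xi\rangle.
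\]
Define $N'$ in the same way from $p'$ and $a'$. The hinge inequality \eqref{eq:hinge} says that $N\geq e_p(Y)$. Thus $N\geq0$, and likewise $N'\geq0$. Since $\E\xi=0$, it follows from \eqref{eq:sub} that
\[
\E|N-N'|\leq\E N+\E N'\leq C\delta.
\]
The term $u(Y)$ cancels in $N-N'$. What remains is $-\eta\sinh(\eps\rho)\langle a-a',\xi\rangle$, together with terms bounded by $C\delta$. Hence
\[
\eta\,\eps\,\E\rho\ \E|\langle a-a',\xi\rangle|\leq C\delta.
\]
As $\xi$ is uniform on $\Sph$, this gives $|a-a'|\leq C\eps/M$. Finally, by (A1) at $z$,
\[
\cosh|pp'|\leq\sqrt{1+|a|^2}\sqrt{1+|a'|^2}-\langle a,a'\rangle\leq1+\tfrac12|a-a'|^2.
\]
So $|pp'|\leq|a-a'|$, which proves \eqref{eq:close}.

\emph{Step 3: counting.} Take a maximal $c\eps$-separated subset of $A$, and let $J$ be its cardinality. The balls of radius $c\eps/2$ around its points are disjoint and lie in $A^\eps$. By (A2),
\[
J\leq C\eps^{-n}m(A^\eps).
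\]
The balls of radius $c\eps$ around the same points cover $A$, so they contain all the points $x_p$. By \eqref{eq:close}, the ball $\Omega$ is a union of $J$ sets of diameter at most $C\eps/M$. Using (A2) again,
\[
m(\Omega)\leq CJ(\eps/M)^n\leq C\,m(A^\eps)\,M^{-n}.
\]
Thus $M\leq C\,m(A^\eps)^{1/n}$. \qed

\subsection{Proof of Theorem \ref{t:small}}

Fix an integer $\ell\geq1$ and a number $\alpha>0$, and assume that $2\ell\eps<1$. For $0\leq i\leq\ell$, set
\[
g_i:=P^{2i}\one_{A_\eps},\qquad G_\eps:=g_0+\dots+g_{\ell-1}.
\]
The functions $P^k\one_{A_\eps}$ with $k\leq2\ell$ vanish outside $B:=B(o,R+1)$. Repeated use of Lemma~\ref{l:invariant} gives $\int g_i\,dm\leq m(A_\eps)+2i\beta_\eps$. Hence
\begin{equation}\label{eq:G}
\int G_\eps\,dm\to0\qquad\text{as }\eps\to0.
\end{equation}

Apply Lemma~\ref{l:two} to $B$. For small $\eps$ and $x\in B$, the measure $P^2(x,\cdot)$ is supported in the closed ball $\bar B(x,2\eps)$. It has a part of mass at least $c_1$ whose density is at most $\eps^{-n}$. So, for $i<\ell$,
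\[
g_{i+1}(x)\leq(1-c_1)\sup_{\bar B(x,2\eps)}g_i+\eps^{-n}\int_{\bar B(x,2\eps)}g_i\,dm.
\]
Outside $B$ this inequality is trivial. By induction on $i$,
\begin{equation}\label{eq:gl}
g_\ell(x)\leq(1-c_1)^\ell+\eps^{-n}\int_{\bar B(x,2\ell\eps)}G_\eps\,dm.
\end{equation}

Let $F\subset\Omega$ be the set where the last term of \eqref{eq:gl} exceeds $\alpha$. If $x\in F^\eps$, then the integral of $G_\eps$ over $B(x,3\ell\eps)$ exceeds $\alpha\eps^n$. By Markov's inequality, Fubini's theorem, (A2) and \eqref{eq:G},
\[
m(F^\eps)\leq C\ell^n\alpha^{-1}\int G_\eps\,dm\to0.
\]
Theorem~\ref{t:abp} then gives $\mathcal O_\eps(F)\to0$.

By the Markov property, the probability that $k+2\ell<\tau$ and $Z_{k+2\ell}\in A_\eps$ is at most $\E_x[g_\ell(Z_k)\one_{k<\tau}]$. On $\Omega$ we have $g_\ell\leq(1-c_1)^\ell+\alpha+\one_F$. Summing over $k$,
\[
\mathcal O_\eps(A_\eps)\leq2\ell\delta+(T+\delta)\big((1-c_1)^\ell+\alpha\big)+\mathcal O_\eps(F).
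\]
Let $\eps\to0$, and then $\ell\to\infty$ and $\alpha\to0$. \qed

\subsection{Proof of Theorem \ref{t:main}}

We first construct the test functions.

\begin{lemma}\label{l:test}
Let $u\in\mathcal D$ and $\alpha>0$. There are a continuous function $f$ and a constant $\Lambda\geq 0$ such that, for every family of geodesic steps,
\begin{itemize}
\item[(i)] $|f-u|\leq\alpha$ on $X$;
\item[(ii)] $P_\eps f-f\leq\Lambda\delta$ on $X$, for all $\eps\in(0,1]$;
\item[(iii)] $\limsup_{\eps\to0}\delta^{-1}(P_\eps f-f)(x)\leq\Delta u(x)+\alpha$ for almost every $x$.
\end{itemize}
\end{lemma}

\begin{proof}
For $s>0$, let
\[
f(x):=\min_{p\in X}\Big(u(p)+\frac{|px|^2}{2s}\Big).
\]
This function is bounded, locally Lipschitz and semiconcave. If $p$ is a minimizer for $x$, then $|px|^2/2s\leq u(x)-u(p)$. The functions $u$ and $\Delta u$ are bounded and uniformly continuous. So $|px|$ tends to zero with $s$, uniformly in $x$, and then so does $|px|^2/s$. We fix $s$ so small that (i) holds and that, for all $x$ and all minimizers $p$,
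\begin{equation}\label{eq:schoice}
|px|\leq1,\qquad\Delta u(p)+(n-1)\frac{|px|^2}{s}\leq\Delta u(x)+\alpha.
\end{equation}

In the hyperbolic plane, the Hessian of half the squared distance from a point is at most $3$ within distance $2$ of that point. Thus \eqref{eq:hinge} gives, for a minimizer $p$ and $\zeta\in\Uparrow_x^p$,
\begin{equation}\label{eq:upper}
f(Y)-f(x)\leq\frac{|pY|^2-|px|^2}{2s}\leq-\frac{\eps\rho\,|px|}{s}\cos\angle(\zeta,\xi)+\frac{3\eps^2}{2s}.
\end{equation}
Taking expectations and using \eqref{eq:meancos}, we obtain (ii).

Next, integrate the inequality $f(x')\leq u(p')+|p'x'|^2/2s$ against an optimal coupling of $H_t(x,\cdot)$ and $H_t(p,\cdot)$. By \eqref{eq:contraction},
\[
H_tf(x)-f(x)\leq H_tu(p)-u(p)+\big(e^{2(n-1)t}-1\big)\frac{|px|^2}{2s}.
\]
Since $u\in\mathcal D$, it follows from \eqref{eq:schoice} that $t^{-1}(H_tf-f)\leq\Delta u+\alpha+o(1)$ as $t\to0$, uniformly on $X$. For a compactly supported Lipschitz function $\phi\geq0$, we deduce that
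\[
-\int\langle\nabla\phi,\nabla f\rangle\,dm=\lim_{t\to0}\frac1t\int\phi\,(H_tf-f)\,dm\leq\int\phi\,(\Delta u+\alpha)\,dm.
\]
To see the equality, write $f=\chi f+(1-\chi)f$, where $\chi$ is a compactly supported Lipschitz function equal to $1$ near the support of $\phi$. The first summand is in the domain of the Dirichlet form. The second contributes $o(t)$ to the integral, by the Gaussian bounds. Now (A5) gives
\begin{equation}\label{eq:trace}
\tr Q_x\leq\Delta u(x)+\alpha\qquad\text{for almost every }x.
\end{equation}

Let $x$ be a regular point where \eqref{eq:perelman} and \eqref{eq:trace} hold. By (A1), the bound \eqref{eq:upper} also holds along every shortest path from $x$. Comparing it with \eqref{eq:perelman}, we get $\langle b,\xi\rangle\leq-s^{-1}|px|\langle\zeta,\xi\rangle$ for a dense set of $\xi\in\Sph$. Hence $b=-s^{-1}|px|\,\zeta$.

Consider the random variable
\[
V_\eps:=\eps^{-2}\big(f(Y)-f(x)-\eps\rho\langle b,\xi\rangle\big).
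\]
By \eqref{eq:upper}, it is at most $3/2s$. On the event $\xi\in D_x(\eps)$, Remark~\ref{r:agree} and \eqref{eq:perelman} give $V_\eps=\frac12\rho^2Q_x(\xi)+o(1)$, uniformly. Applying \eqref{eq:polar} to the shell $\mathcal S(x,\eps,\eps)$, we see that this event has probability at least $\theta_x(2\eps)$, which tends to $1$. Since $\E\xi=0$,
\[
\limsup_{\eps\to0}\frac{P_\eps f(x)-f(x)}{\eps^2}=\limsup_{\eps\to0}\E V_\eps\leq\frac{\E\rho^2}{2n}\,\tr Q_x.
\]
Together with \eqref{eq:trace} and the definition of $\delta$, this proves (iii).
\end{proof}

Let $u\in\mathcal D$, let $T>0$, and let $K\subset X$ be bounded. We claim that
\begin{equation}\label{eq:dynkin}
\lim_{\eps\to0}\ \sup_{x\in K}\ \max_{k\leq T/\delta}\ \Big|\E_x\Big[u(Z_k)-u(x)-\delta\sum_{i<k}\Delta u(Z_i)\Big]\Big|=0.
\end{equation}
Fix $\alpha>0$, and take $f$ and $\Lambda$ from Lemma~\ref{l:test}. By \eqref{eq:max}, there is a ball $\Omega\supset K$ whose exit index satisfies $\Prob_x(\tau\leq T/\delta)\leq\alpha$ for all $x\in K$ and all $\eps$. Let
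\[
A_\eps:=\{x\in\Omega\mid P_\eps f(x)-f(x)>\delta(\Delta u(x)+2\alpha)\}.
\]
By (iii) we have $m(A_\eps)\to0$, so $\mathcal O_\eps(A_\eps)\to0$ by Theorem~\ref{t:small}. By (ii) and the Markov property, for $k\leq T/\delta$,
\[
\E_x\Big[f(Z_{k\wedge\tau})-f(x)-\delta\sum_{i<k\wedge\tau}\Delta u(Z_i)\Big]\leq2\alpha T+\big(\Lambda+\|\Delta u\|_\infty\big)\,\mathcal O_\eps(A_\eps).
\]
Replacing $f$ by $u$ changes the left-hand side by at most $2\alpha$. Replacing $k\wedge\tau$ by $k$ then changes it by at most $\alpha(2\|u\|_\infty+T\|\Delta u\|_\infty)$. Letting $\eps\to0$ and then $\alpha\to0$, we get the upper half of \eqref{eq:dynkin}. The same argument for $-u$ gives the lower half.

The bound \eqref{eq:max} is uniform in the starting point. It tends to zero as $r\to\infty$ for fixed $t$, and as $t\to0$ for fixed $r$. Hence the processes $Z_{\lfloor t/\delta\rfloor}$ satisfy the compact containment condition and, by the Markov property, the tightness criterion of \cite[Ch.~3, Thm.~8.6]{EK}. Their jumps have size at most $\eps$, so every limit process $(z_t)$ is continuous. It starts at $x$.

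By \eqref{eq:dynkin}, the Markov property and compact containment,
\[
u(z_t)-\int_0^t\Delta u(z_r)\,dr
\]
is a martingale for every $u\in\mathcal D$. By uniqueness for the martingale problem, $(z_t)$ is Brownian motion started at $x$. \qed

\subsection{Proof of Corollary \ref{c:chernoff}}

Brownian paths are continuous, so Theorem~\ref{t:main} gives $P_\eps^{\lfloor t/\delta\rfloor}\psi(x_\eps)\to H_t\psi(x)$ whenever $x_\eps\to x$. Since $H_t\psi$ is continuous, the convergence is uniform on bounded sets.

Let $X$ be compact, and let $\pi$ be a weak limit point of $\pi_\eps$. Passing to the limit in $\pi_\eps(\psi)=\pi_\eps(P_\eps^{\lfloor t/\delta\rfloor}\psi)$, we get $\pi(\psi)=\pi(H_t\psi)$ for all $t$. As $t\to\infty$, the function $H_t\psi$ converges uniformly to the average of $\psi$ with respect to $m$. Hence $\pi=m/m(X)$. \qed

\appendix

\section{Measurability of the gradient exponential step}\label{a:borel}

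Let $\psi$ be bounded and continuous. We check that
\[
I(x,t):=\frac{1}{|\Sigma_x|}\int_{\Sigma_x}\psi(\gexp_x(t\xi))\,d\xi
\]
is a Borel function of $(x,t)\in X\times(0,\infty)$. Integration in $t$ then shows that Example~\ref{ex:gexp} defines a Markov kernel.

Let $0<|xz|<t$ and $\xi\in\Uparrow_x^z$. The point $\gexp_x(t\xi)$ is reached by following, from $z$, a gradient curve of a fixed function of the distance to $x$. The time of travel is a continuous function of $|xz|$ and $t$. By the uniqueness and stability of gradient curves \cite[\S2 and \S3]{Pet07}, this point does not depend on $\xi$, and it is a continuous function $\Gamma(x,z,t)$.

For $r<t$, let $I_r(x,t)$ be the average of $\psi(\Gamma(x,\cdot,t))$ over $B(x,r)$. It is continuous in $(x,t)$. Apply \eqref{eq:polar} to the non-negative functions $\one_{B(x,r)}\big(\|\psi\|_\infty\pm\psi(\Gamma(x,\cdot,t))\big)$. This gives
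\[
|I_r(x,t)-I(x,t)|\leq2\|\psi\|_\infty\Big(1-\frac{m(B(x,r))}{|\Sigma_x|\int_0^r\sinh^{n-1}s\,ds}\Big).
\]
By (A2), the right-hand side tends to zero with $r$. So $I$ is a pointwise limit of continuous functions, and hence Borel.

\begin{thebibliography}{99}

\bibitem{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin. \emph{Alexandrov geometry: foundations}. Graduate Studies in Mathematics 236, Amer. Math. Soc., 2024.

\bibitem{AB} L.~Ambrosio and J.~Bertrand. DC calculus. \emph{Math. Z.}, 288:1037--1080, 2018.

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.}, 163:1405--1490, 2014.

\bibitem{ABP} \'A.~Arroyo, P.~Blanc and M.~Parviainen. H\"older regularity for stochastic processes with bounded and measurable increments. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 40:215--258, 2023.

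\bibitem{BMS} E.~Bru\`e, A.~Mondino and D.~Semola. The metric measure boundary of spaces with Ricci curvature bounded below. \emph{Geom. Funct. Anal.}, 33:593--636, 2023.

\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman. A.~D.~Alexandrov spaces with curvature bounded below. \emph{Russian Math. Surveys}, 47(2):1--58, 1992.

\bibitem{Cab} X.~Cabr\'e. Nondivergent elliptic equations on manifolds with nonnegative curvature. \emph{Comm. Pure Appl. Math.}, 50:623--665, 1997.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov processes: characterization and convergence}. Wiley, 1986.

\bibitem{GKO} N.~Gigli, K.~Kuwada and S.~Ohta. Heat flow on Alexandrov spaces. \emph{Comm. Pure Appl. Math.}, 66:307--331, 2013.

\bibitem{JLZ} R.~Jiang, H.~Li and H.~Zhang. Heat kernel bounds on metric measure spaces and some applications. \emph{Potential Anal.}, 44:601--627, 2016.

\bibitem{Jor} E.~J{\o}rgensen. The central limit problem for geodesic random walks. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 32:1--64, 1975.

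\bibitem{KLP} V.~Kapovitch, A.~Lytchak and A.~Petrunin. Metric-measure boundary and geodesic flow on Alexandrov spaces. \emph{J. Eur. Math. Soc.}, 23:29--62, 2021.

\bibitem{KT} H.-J.~Kuo and N.~S.~Trudinger. Linear elliptic difference inequalities with random coefficients. \emph{Math. Comp.}, 55:37--53, 1990.

\bibitem{KMS} K.~Kuwae, Y.~Machigashira and T.~Shioya. Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces. \emph{Math. Z.}, 238:269--316, 2001.

\bibitem{Law} G.~F.~Lawler. Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.}, 87:81--87, 1982.

\bibitem{MS} A.~Mondino and D.~Semola. Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds. arXiv:2107.12344.

\bibitem{OS} Y.~Otsu and T.~Shioya. The Riemannian structure of Alexandrov spaces. \emph{J. Differential Geom.}, 39:629--658, 1994.

\bibitem{Per} G.~Perelman. DC structure on Alexandrov space. Preprint, 1994.

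\bibitem{PP} G.~Perelman and A.~Petrunin. Quasigeodesics and gradient curves in Alexandrov spaces. Preprint, 1995.

\bibitem{Pet98} A.~Petrunin. Parallel transportation for Alexandrov space with curvature bounded below. \emph{Geom. Funct. Anal.}, 8:123--148, 1998.

\bibitem{Pet03} A.~Petrunin. Harmonic functions on Alexandrov spaces and their applications. \emph{Electron. Res. Announc. Amer. Math. Soc.}, 9:135--141, 2003.

\bibitem{Pet07} A.~Petrunin. Semiconcave functions in Alexandrov's geometry. In \emph{Surveys in differential geometry XI}, pages 137--201. International Press, 2007.

\bibitem{Pet11} A.~Petrunin. Alexandrov meets Lott--Villani--Sturm. \emph{M\"unster J. Math.}, 4:53--64, 2011.

\bibitem{Pin} M.~A.~Pinsky. Isotropic transport process on a Riemannian manifold. \emph{Trans. Amer. Math. Soc.}, 218:353--360, 1976.

\bibitem{vR} M.-K.~von Renesse. Intrinsic coupling on Riemannian manifolds and polyhedra. \emph{Electron. J. Probab.}, 9:411--435, 2004.

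\bibitem{St98} K.-T.~Sturm. Diffusion processes and heat kernels on metric spaces. \emph{Ann. Probab.}, 26:1--55, 1998.

\bibitem{St06} K.-T.~Sturm. On the geometry of metric measure spaces II. \emph{Acta Math.}, 196:133--177, 2006.

\bibitem{ZZ10} H.-C.~Zhang and X.-P.~Zhu. Ricci curvature on Alexandrov spaces and rigidity theorems. \emph{Comm. Anal. Geom.}, 18:503--553, 2010.

\bibitem{ZZ12} H.-C.~Zhang and X.-P.~Zhu. Yau's gradient estimates on Alexandrov spaces. \emph{J. Differential Geom.}, 91:445--522, 2012.

\end{thebibliography}

\end{document}
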